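\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ov}{\mathfrak{p}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\hs}[1]{\|#1\|_{\mathrm{hs}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}

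\title[Mesoscopic CLT with finite variance]{Mesoscopic central limit theorem for non-Hermitian random matrices with finite variance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Girko's formula, linear statistics, Gaussian free field, heavy tails, characteristic flow}

\begin{document}

\begin{abstract}
We prove a central limit theorem for the bulk linear statistics $\sum_i f((\sigma_i-z_0)/\ell)$ of an $n\times n$ matrix with real or complex i.i.d.\ entries $n^{-1/2}\chi$. We assume only that $\chi$ has mean zero and variance one, and we allow every scale $\ell\to0$ with $\ell\sqrt n\to\infty$. The limit is the Gaussian free field if and only if $\ell^4\,\E\min(|\chi|^4,n^2)\to0$. This condition holds for all entry laws when $\ell\lesssim n^{-1/4}$. When it fails, the large entries add an explicit Gaussian term proportional to $\int f$. Previous results required all moments of $\chi$ and $\ell\ge n^{-1/2+\epsilon}$. The proof rests on resolvent estimates that lose no factor growing with $n$.
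\end{abstract}

\maketitle

\section{Introduction}

Let $\sigma_1,\dots,\sigma_n$ be the eigenvalues of an $n\times n$ matrix $X$ whose entries are independent copies of $n^{-1/2}\chi$, where $\E\chi=0$ and $\E|\chi|^2=1$. These two conditions suffice for the circular law \cite{TV2}. We study the fluctuations around it in a window of size $\ell$ near a point $|z_0|<1$,
\begin{equation}\label{Ln}
L_n(f):=\sum_i f_n(\sigma_i)-\E\sum_i f_n(\sigma_i),\qquad f_n(z):=f\Big(\frac{z-z_0}{\ell}\Big).
\end{equation}

On the macroscopic scale $\ell=1$, convergence to the Gaussian free field (GFF) was proved by Rider and Vir\'ag \cite{RV} for the Ginibre ensemble. Cipolloni, Erd\H{o}s and Schr\"oder extended it, with a fourth cumulant correction, to general entries \cite{CES1,CES2}. The same authors \cite{CES3} then treated the scales $\ell=n^{-a}$, $0<a<1/2$. For real-valued $f\in H^2_0$ they proved
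\begin{equation}\label{gff}
L_n(f)\Longrightarrow \mathcal N\Big(0,\frac1{4\pi}\|\nabla f\|_{L^2}^2\Big),
\end{equation}
provided that $\E\chi^2=0$ and all moments of $\chi$ are finite. This has been extended to several times of the Ornstein--Uhlenbeck flow \cite{BCH}, and to minors and real entries \cite{CEK1}. A version at the edge is outlined in \cite{CEX}. These results, like the perimeter law for counting statistics \cite{CEK2}, assume all moments, and the mesoscopic ones stay a power of $n$ above the microscopic scale. Closer to that scale, a CLT for counting statistics is known under four moment matching \cite[Corollary 10]{TV3}, and \cite{CL} controls the regularised log-determinant down to polylogarithmic scales.

Two questions remain in the bulk: whether \eqref{gff} holds as soon as the window contains a diverging number of eigenvalues, and which entry laws it holds for. We answer both. Put
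\begin{equation}\label{Kn}
\K_n:=\E\min(|\chi|^4,n^2).
\end{equation}
Since $\min(|\chi|^4,n^2)\le n|\chi|^2$, dominated convergence gives $\K_n=o(n)$. If $\int f\neq0$, we show that $L_n(f)$ is asymptotically Gaussian for every $\chi$ and every $n^{-1/2}\ll\ell\ll1$. Its variance is that of the GFF plus an explicit term of order $\ell^4\K_n$. So finite variance alone gives the GFF up to the scale $n^{-1/4}$, and in general it does not beyond. For Hermitian matrices, related effects of a diverging fourth moment were found in \cite{BGM} on the global scale and in \cite{He} for sparse matrices on mesoscopic scales.

As in \cite{CES3}, we use Girko's formula and distinguish three regimes of the parameter $\eta$ that regularises the singular values of $X-z$. Our thresholds are constant multiples of $1/n$.

\begin{description}
\item[Sub-critical, $\eta\le\delta/n$] We prove that the diagonal resolvent entries have bounded moments at $\eta\sim1/n$, although $\chi$ has only two. Together with \cite{TV1}, this makes the regime negligible. The same bounds let us replace $X$ by $A+\sqrt t\,X^{\rm Gin}$ at a cost $O(t)$, where $t$ is a small \emph{constant}, $A$ is i.i.d.\ and $X^{\rm Gin}$ is a Ginibre matrix.
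\item[Critical, $\delta/n\le\eta\le K/n$] We show that the resolvent traces at $z_1$ and $z_2$ decorrelate whenever $n|z_1-z_2|^2\to\infty$.
\item[Super-critical, $\eta\ge K/n$] Along the characteristic flow, the log-determinant splits into a martingale, which gives the GFF, and the log-determinant of $A$ at $\eta\sim t$. The latter is smooth in $z$ and contains the whole effect of the heavy tails.
\end{description}

The main difficulty in the flow is the unstable mode of $G^{z_1}G^{z_2}$. Errors in this mode accumulate over about $\log n$ scales, which is too much when $n\ell^2$ diverges slowly. We follow instead the \emph{logarithm} of the Hilbert--Schmidt distance between the two resolvents. It satisfies a logistic equation with errors that are summable over the scales.

Several ingredients come from earlier work. The method of characteristics (see e.g.\ \cite{HL}) was applied to two resolvents in \cite{CES3}, and the limiting field was obtained from the driving noise in \cite{BCH}. Decorrelation through singular vector overlaps is from \cite{CES1}; see also \cite{CEK2}. Our comparison is a variant of those in \cite{EYY,TV3,CEK2}. Johansson \cite{Jo} observed, for Hermitian matrices, that with a Gaussian component of constant size two moments suffice for bulk universality. Resolvent bounds without logarithmic losses were proved for Wigner matrices in \cite{CMS}. The saddle point argument in Appendix~\ref{app:hard} is in the spirit of \cite{BAP}.

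\subsection*{Notations and conventions}
We write $\av R$ for the normalised trace, $\|R\|$ for the operator norm, and $\hs R:=\av{RR^*}^{1/2}$. The norm of $L^p(\PP)$ is $\|\cdot\|_p$. A $2n\times2n$ matrix has four $n\times n$ blocks $R_{[11]},\dots,R_{[22]}$, and $j':=n+j$. The projections onto the two halves of $\C^{2n}$ are $E_1,E_2$, and $E:=E_1-E_2$. Constants $c,C$, including those implicit in $O(\cdot)$, $\lesssim$ and $\sim$, may depend on $\chi$, $f$, $\varrho$ and on the order of the moments and derivatives considered. Dependence on other parameters is indicated. We take $n$ large depending on all fixed parameters.

\section{Main result}

\begin{assumption}\label{ass}
The law of $\chi$ does not depend on $n$, and $\E\chi=0$, $\E|\chi|^2=1$. Either $|\E\chi^2|<1$ (the complex case, $\beta=2$), or $\chi$ is real (the real case, $\beta=1$).
\end{assumption}

The last sentence is no restriction: if $|\E\chi^2|=1$, then $\chi$ is real up to a constant phase.

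Fix $0<\varrho<1/4$ and a continuous, compactly supported $f\colon\C\to\R$ with $\Delta f\in L^q$ for some $q>1$. This includes $H_0^2$. Let $z_0=z_0(n)$ and $\ell=\ell(n)$ satisfy
\begin{equation}\label{scales}
|z_0|\le1-2\varrho,\qquad \ell\to0,\qquad n\ell^2\to\infty .
\end{equation}
With $f_n$ as in \eqref{Ln} and $\tilde f_n(z):=f_n(\bar z)$, the GFF variance is
\[
V_n:=\frac1{4\pi}\int|\nabla f_n|^2\,\dd^2z+\frac{\one_{\beta=1}}{4\pi}\int\nabla f_n\cdot\nabla\tilde f_n\,\dd^2z .
\]
The variance due to the large entries is
\begin{equation}\label{Un}
U_n:=n^2\,\E\,\psi_n\big(|\chi|^2/n\big)^2,\qquad \psi_n(w):=-\frac1\pi\int f_n(z)\frac{w(1+w)}{(1+w(1-|z|^2))^2}\,\dd^2z .
\end{equation}
Let $m\ge0$ be an integer such that $f$ is orthogonal to all polynomials in $z,\bar z$ of degree less than $m$. The choice $m=0$ is always allowed. Set
\[
\Sigma_n^2:=1+\ell^{4+2m}\K_n .
\]

\begin{theorem}\label{main}
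Suppose that Assumption~\ref{ass} and \eqref{scales} hold, and let $\mathcal Z$ be a standard real Gaussian. Then for every integer $k\ge1$,
\begin{equation}\label{clt}
\E\,L_n(f)^k=(V_n+U_n)^{k/2}\,\E\mathcal Z^k+o(\Sigma_n^k).
\end{equation}
If $\E|\chi|^4<\infty$, then in addition
\begin{equation}\label{mean}
\E\sum_if_n(\sigma_i)=\frac{n\ell^2}\pi\int f\,\dd^2z+\frac{\one_{\beta=1}}{4\pi}\int\Delta f_n(z)\log|\Im z|\,\dd^2z+o(1).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
Assume in addition that $\int f\ne0$.
\begin{enumerate}
\item[(i)] We have $U_n\sim\ell^4\K_n$, and $L_n(f)/\sqrt{V_n+U_n}$ converges to $\mathcal Z$ in distribution and in all moments.
\item[(ii)] The GFF limit $L_n(f)/\sqrt{V_n}\Rightarrow\mathcal Z$ holds if and only if $\ell^4\K_n\to0$.
\item[(iii)] It holds for every $\chi$ satisfying Assumption~\ref{ass} if and only if $\ell=O(n^{-1/4})$.
\item[(iv)] For $\ell=n^{-a}$, $0<a<1/2$, it holds if and only if $x^{4-8a}\,\PP(|\chi|>x)\to0$ as $x\to\infty$.
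\end{enumerate}
\end{corollary}

\begin{remark}
We always have $U_n\lesssim\ell^{4+2m}\K_n$. So if $\ell^4\K_n\to0$, for instance if $\E|\chi|^4<\infty$, the GFF limit holds for all $f$. Joint convergence and complex-valued $f$ follow by linearity. For arbitrary $\chi$ and $\ell=n^{-a}$, the GFF limit holds for all $f$ with $a(4+2m)\ge1$.
\end{remark}

\begin{remark}
Theorem~\ref{main} contains \cite[Theorem 2.1]{CES3} apart from its polynomial rate of convergence; we obtain no rate. We do not treat the edge $|z_0|=1$. The condition $n\ell^2\to\infty$ is necessary already for the Ginibre ensemble.
\end{remark}

\section{Proof strategy}

For an $n\times n$ matrix $Y$ and $\eta>0$, let
\[
H:=\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix},\qquad
G(Y,\eta):=(H-\ii\eta)^{-1}=\begin{pmatrix}\ii\eta(YY^*+\eta^2)^{-1}&Y(Y^*Y+\eta^2)^{-1}\\(Y^*Y+\eta^2)^{-1}Y^*&\ii\eta(Y^*Y+\eta^2)^{-1}\end{pmatrix}.
\]
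Put $J:=\Im G$, $g:=\av J$ and $\Phi:=\log\det(Y^*Y+\eta^2)$. For $Y=X-z$ we write $g_X(z,\eta)$ and $\Phi_X(z,\eta)$. The matrix $J$ is block diagonal, and
\begin{equation}\label{basic}
J=\eta GG^*,\qquad G^*=-EGE,\qquad \av G=\ii g,\qquad\av{GE}=0,\qquad\partial_\eta\Phi=2ng .
\end{equation}
We often change $\eta$ by a bounded factor, using that
\begin{equation}\label{mono}
\eta J\ \text{is increasing and}\ J/\eta\ \text{is decreasing in }\eta .
\end{equation}
Throughout, $|z|\le1-\varrho$ and $v_*(z):=\sqrt{1-|z|^2}$.

Girko's formula reads
\[
\sum_if_n(\sigma_i)=\I\big(\Phi_X(\cdot,0)\big),\qquad \I(\phi):=\frac1{4\pi}\int\Delta f_n\,\phi\,\dd^2z .
\]
Note that $\psi_n(w)=\I(\log(1+wv_*^2))$. Scaling, integration by parts and Taylor expansion give
\begin{equation}\label{Ib}
\I(1)=0,\qquad\|\I(\phi)\|_p\lesssim\sup_{z\in\operatorname{supp}f_n}\|\phi(z)\|_p,\qquad|\I(\phi)|\lesssim\ell^{2+m}\sup|\nabla^{2+m}\phi| .
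\end{equation}
For $0<\delta\le1$ we define the regularised statistic $\Lambda_\delta(X):=\I(\Phi_X(\cdot,\delta/n))$.

We next introduce the ensemble with a Gaussian component. Let $\mu$ be the law of $\chi$ on $\R^\beta$.

\begin{lemma}\label{lem:nu}
There is a compactly supported signed measure $\nu$ on $\R^\beta$ such that $\mu+t\nu\ge0$ for small $t>0$, and $\int P\,\dd\nu=-\frac1{2\beta}\Delta P(0)$ for all polynomials $P$ of degree at most three.
\end{lemma}

From now on $t>0$ is small and independent of $n$. Let $A=(a_{ij})$ be such that the $\sqrt n\,a_{ij}$ are i.i.d.\ with law $\mu+t\nu$. This law is centred and has variance $1-t$. Put
\[
X_s:=A+n^{-1/2}B_s,\qquad0\le s\le t,
\]
where the entries of $B$ are independent standard Brownian motions, real for $\beta=1$ and complex for $\beta=2$.

All entry laws used below are $\mu$, convolutions of $\mu+t\nu$ with centred Gaussians of variance at most $t$, or mixtures or conjugates of these. They form one family of centred laws, with variances in $[1-\varrho,1]$ and uniformly integrable squares. We call them \emph{admissible}. The constants in the next proposition are uniform over this family, and in particular independent of $t$.

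\begin{proposition}[A priori bounds]\label{prop:ap}
Let $\sqrt nX$ have i.i.d.\ entries with an admissible law, and let $\eta\ge\delta/n$. Then
\begin{equation}\label{ap1}
\|g_X(z,\eta)\|_p\le C_\delta,\qquad\PP\big(g_X(z,\eta)>C\big)\le\frac C{n\eta}.
\end{equation}
Let $\Phi^\zeta$ be the value of $\Phi_X(z,\eta)$ when one entry $x_{ij}$ is replaced by $\zeta\in\C$. Then for all $l\ge1$ and all $\zeta$,
\begin{equation}\label{ap2}
\|\nabla_\zeta^l\Phi^\zeta\|_p\le C_\delta,\qquad\|\Phi^\zeta-\Phi^0\|_p\le C_\delta\log(2+|\zeta|).
\end{equation}
\end{proposition}

\begin{proposition}[Sub-critical regime]\label{prop:sub}
We have $\limsup_n\|\sum_if_n(\sigma_i)-\Lambda_\delta(X)\|_p\le C\delta^c$.
\end{proposition}

\begin{proposition}[Comparison]\label{prop:gft}
Let $c_n$ be deterministic and $F:=(\Lambda_\delta-c_n)/\Sigma_n$. For even $p$ and $k\le p$,
\[
|\E F(X)^k-\E F(X_t)^k|\le C_\delta\,t\,\big(1+\E F(X_t)^p\big).
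\]
\end{proposition}

\begin{proposition}[Critical regime]\label{prop:crit}
For each fixed $y>0$ we have $\|\I(g_{X_t}(\cdot,y/n))\|_p\to0$.
\end{proposition}

\begin{proposition}[Super-critical regime]\label{prop:sup}
Let $\mathcal H_n:=\sum_{i,j}\big(\psi_n(|a_{ij}|^2)-\E\psi_n(|a_{ij}|^2)\big)$. There are deterministic $c_n$ and, on an extended probability space, centred Gaussians $\mathcal Z_n$ of variance $V_n$, independent of $A$, such that
\[
\limsup_n\frac1{\Sigma_n}\Big\|\I\Big(\Phi_{X_t}\Big(\cdot,\frac{v_*(z_0)}{tn}\Big)\Big)-c_n-\mathcal Z_n-\mathcal H_n\Big\|_p\le Ct^{1/6}.
\]
If $\E|\chi|^4<\infty$, then $c_n$ is given by the right hand side of \eqref{mean}.
\end{proposition}

Propositions~\ref{prop:crit} and~\ref{prop:sup} are proved in Section~\ref{sec:gauss}. Lemma~\ref{lem:nu} and Proposition~\ref{prop:gft} are proved in Section~\ref{sec:gft}. Propositions~\ref{prop:ap} and~\ref{prop:sub} are proved in Appendix~\ref{app:ap}, which does not use Sections~\ref{sec:main} and~\ref{sec:gauss}.

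\section{CLT for linear statistics: Proof of Theorem~\ref{main}}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{main}]
By \eqref{Ib} we have $|\psi_n(w)|\lesssim\ell^{2+m}(w\wedge1)$. Hence $U_n\lesssim\ell^{4+2m}\K_n$. Since $\nu$ has compact support, it also follows that $\Var\mathcal H_n=U_n+O(\ell^{4+2m})$. The summands of $\mathcal H_n$ are independent and $O(\ell^2)$, so its higher cumulants are $O(\ell^2\Sigma_n^2)$. Therefore $\mathcal Z_n+\mathcal H_n$ has the moments on the right of \eqref{clt}.

By \eqref{basic},
\[
\Lambda_\delta(X_t)=\I\Big(\Phi_{X_t}\Big(\cdot,\frac{v_*(z_0)}{tn}\Big)\Big)-2\int_\delta^{v_*(z_0)/t}\I\big(g_{X_t}(\cdot,y/n)\big)\,\dd y .
\]
The integral tends to zero in $L^p$, by Proposition~\ref{prop:crit}, \eqref{ap1} and dominated convergence. Apply Propositions~\ref{prop:sup}, \ref{prop:gft} and~\ref{prop:sub}, in this order. For $t$ small depending on $\delta$ we get
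\[
\limsup_n\Sigma_n^{-k}\Big|\E\Big(\sum_if_n(\sigma_i)-c_n\Big)^k-(V_n+U_n)^{k/2}\E\mathcal Z^k\Big|\le Ct^{1/6}+C_\delta t+C\delta^c .
\]
The case $k=1$ shows that $c_n$ may be replaced by $\E\sum_if_n(\sigma_i)$, with an error of the same form. Letting $t\to0$ and then $\delta\to0$ proves \eqref{clt}. If $\E|\chi|^4<\infty$, then $\Sigma_n\to1$, and the case $k=1$ proves \eqref{mean}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Here $m=0$, and \eqref{Un} gives $|\psi_n(w)|\sim\ell^2(w\wedge1)$ uniformly in $w$. Thus $U_n\sim\ell^4\K_n$. Also $V_n\sim1$. For $\beta=1$ this follows from $V_n=\frac1{8\pi}\|\nabla(f_n+\tilde f_n)\|_{L^2}^2$ and the Poincar\'e inequality on a set of area $O(\ell^2)$. So $V_n+U_n\sim\Sigma_n^2$, which gives (i) and (ii).

If $n\ell^4$ is bounded, then $\ell^4\K_n\to0$ because $\K_n=o(n)$. Otherwise choose a sequence $n_j$ with $\sum_j(n_j\ell(n_j)^4)^{-1}$ small. There is then a $\chi$ satisfying Assumption~\ref{ass} with $\PP(|\chi|=\sqrt{n_j})=n_j^{-2}\ell(n_j)^{-4}$, and $\ell^4\K_n\ge1$ along $n_j$. This proves (iii). Part (iv) follows from
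\[
n^2\,\PP(|\chi|>\sqrt n)\le\K_n=\int_0^{\sqrt n}4x^3\,\PP(|\chi|>x)\,\dd x.\qedhere
\]
\end{proof}

\section{Matrices with a Gaussian component: Proof of Propositions~\ref{prop:crit} and~\ref{prop:sup}}\label{sec:gauss}

Let $T=T_n\to t$ be deterministic. Define the random number $v(z)>0$ by $g_A(z,Tv(z))=v(z)$. We follow the resolvent along the characteristic
\[
G_s(z):=G\big(X_s-z,\,v(z)\tau\big),\qquad\tau:=T-s .
\]
For two points $z_1\neq z_2$ write $G_j=G_s(z_j)$, $J_j=\Im G_j$, $g_j=\av{J_j}$, $v_j=v(z_j)$ and $D=G_1-G_2$. We track the quantities
\begin{equation}\label{obs}
\begin{gathered}
e_j:=g_j/v_j-1,\qquad h:=v_1e_1-v_2e_2,\qquad\alpha_{jl}:=\tau\av{G_jG_l},\qquad b:=\tau\av{G_1EG_2^*},\\
k:=\tau\av{G_1G_2^*},\qquad u:=\tfrac\tau2\hs D^2,\qquad\ov:=\av{J_1J_2}.
\end{gathered}
\end{equation}
All of them except $b$ are real. By \eqref{basic},
\begin{equation}\label{ward}
\tau\hs{G_j}^2=1+e_j,\qquad k=1-u+\frac{e_1+e_2}2,\qquad b=\tau\av{DEG_2^*},\qquad\ov=\frac{k-\alpha_{12}}{2\tau}.
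\end{equation}
We also use the operators
\[
\cS[R]:=\av R-\av{RE}E,\qquad\cT[R]:=\begin{pmatrix}0&R_{[21]}^{\mathsf t}\\R_{[12]}^{\mathsf t}&0\end{pmatrix}.
\]

\subsection{The initial data}
Put
\[
\mathcal N(z_1,z_2):=t^2+(1-t)\big(tv_*(z_1)^2+tv_*(z_2)^2+|z_1-z_2|^2\big)\sim t+|z_1-z_2|^2 .
\]

\begin{lemma}\label{lem:init}
There is an event $\Omega$, determined by $A$, with $\PP(\Omega^c)\le e^{-\sqrt n}$, on which the following holds. The function $v$ is well defined and $v\to v_*$ in $C^1$, uniformly on $\Omega$. At $s=0$ we have $e_j=h=0$ and, writing $u_0$ for the value of $u$,
\begin{equation}\label{init}
u_0=\frac{|z_1-z_2|^2}{\mathcal N(z_1,z_2)}\big(1+O(t)\big),\qquad|\alpha_{jl}|\lesssim t,\qquad|b|\lesssim\sqrt{tu_0}.
\end{equation}
Moreover, the solution $\bar\eta(z)$ of $T\,\E g_A(z,\bar\eta)=\bar\eta$ converges to $tv_*$ with all derivatives. Each diagonal entry of $J(A-z,\bar\eta(z))$ converges to $v_*(z)$ in probability.
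\end{lemma}

\begin{proof}
We only need $\eta$ in a fixed compact subset of $(0,\infty)$. There $G$ and all its derivatives in $z,\eta$ have bounded norm, and $G$ is a Lipschitz function of $A$ for $\hs\cdot$. Truncating and recentring the entries changes $A$ by an arbitrarily small amount in $\E\hs\cdot^2$. For bounded entries, the $*$-moments of $A$ have the same limits as those of a complex Ginibre matrix. Hence normalised traces of products of resolvents and block constant matrices have their Ginibre limits. By \cite[Section 5]{CES1}, these are obtained by replacing $G$ with $M$, and $G_1RG_2$ with
\[
\big(1-(1-t)M_1\cS[\cdot]M_2\big)^{-1}[M_1RM_2].
\]
Here $M$ is the solution with $\Im M>0$ of
\[
-M^{-1}=Z+\ii\eta+(1-t)\cS[M],\qquad Z:=\begin{pmatrix}0&z\\\bar z&0\end{pmatrix}.
\]
Changing one row of $A$ changes these traces by $O_t(1/n)$. By McDiarmid's inequality and a net argument, they converge uniformly in $z_j,\eta_j$ on an event $\Omega$ of the stated probability.

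At $\eta=tv_*$ we have $M=\ii v_*-Z$, so $g/\eta\to1/t$. Jensen's inequality gives
\begin{equation}\label{strict}
\partial_\eta(g/\eta)\le-2\eta(g/\eta)^2,
\end{equation}
and the same for $\E g$. By the implicit function theorem, $Tv$ and $\bar\eta$ exist, converge uniformly to $tv_*$, and have bounded derivatives of all orders. By interpolation, all these convergences hold with derivatives.

Write $w_j=v_*(z_j)$ and $d=|z_1-z_2|$. The limit $Q$ of the $2\times2$ matrix $(2\av{E_aG_1E_bG_2^*})_{a,b}$ solves
\[
Q=Q^0+(1-t)Q^0\begin{pmatrix}0&1\\1&0\end{pmatrix}Q,\qquad Q^0=\begin{pmatrix}w_1w_2&z_1\bar z_2\\\bar z_1z_2&w_1w_2\end{pmatrix}.
\]
This system has determinant $\mathcal N$. Its solution is given by $\mathcal NQ_{11}=\mathcal NQ_{22}=w_1w_2$ and $\mathcal NQ_{12}=\mathcal N\overline{Q_{21}}=z_1\bar z_2-(1-t)(1-w_1^2-w_2^2)$. Consequently, at $s=0$,
\begin{gather*}
\mathcal Nu\to\Big(1-\frac t2\Big)d^2+\frac t2(w_1-w_2)^2,\qquad\mathcal Nb\to-\ii t\,\Im(z_1\bar z_2),\\
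\mathcal N\alpha_{12}\to t^2(1-w_1^2-w_2^2)+\frac t2\big((w_1-w_2)^2-d^2\big),
\end{gather*}
in $C^2$ as functions of $(z_1,z_2)$. The functions $b$, $u$ and $\nabla u$ vanish on the diagonal. So the errors are $o(d)$ for $b$ and $o(d^2)$ for $u$, and \eqref{init} follows. The statement on the diagonal entries follows from the Schur formula \eqref{schur} with $|S|=1$ and Lemma~\ref{lem:quad}(i).
\end{proof}

\subsection{The characteristic flow}
Let $\dd H$ be the Hermitisation of $n^{-1/2}\dd B$. Then
\[
\dd H\,R\,\dd H=\big(\cS[R]+\one_{\beta=1}n^{-1}\cT[R]\big)\dd s .
\]
We use two rules throughout.
\begin{itemize}
\item[(R1)] The quadratic variation of $\av{R\,\dd H}$ is at most $Cn^{-2}\hs R^2\,\dd s$.
\item[(R2)] The $\cT$-part of $\av{R\,\dd H\,R'\,\dd H}$ is at most $n^{-1}\hs R\hs{R'}\,\dd s$. It vanishes if $R$ or $R'$ is block diagonal.
\end{itemize}
For a time dependent $\eta$, It\^o's formula gives
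\begin{equation}\label{dG}
\dd G=-G\,\dd H\,G+\mathcal R\,\dd s,\qquad\mathcal R:=\ii(g+\dot\eta)G^2+\one_{\beta=1}n^{-1}G\cT[G]G .
\end{equation}
On our characteristic $g_j+\dot\eta_j=v_je_j$. By \eqref{basic}, the $\cS$-parts of the covariation terms in $\dd\av{G_1G_2^*}$, $\dd\av{G_1G_2}$ and $\dd\av{G_1EG_2^*}$ are, respectively, $\tau^{-2}\dd s$ times
\begin{equation}\label{ric}
k^2-|b|^2,\qquad\alpha_{12}^2-|b|^2,\qquad(k+\alpha_{12})b .
\end{equation}

We first show that all errors in the evolution of the overlap $\ov$ are multiplicative. For later use we allow two different driving noises.

\begin{lemma}\label{lem:ov}
Let $\dd Y_j=n^{-1/2}\dd B_j$ for $j=1,2$. Assume that the pairs $((B_1)_{ab},(B_2)_{ab})$ are i.i.d.\ centred $\C^2$-valued Brownian motions with $\E|(B_j)_{ab}(1)|^2=1$. Let $G_j=G(Y_j,\eta_j)$, where $\eta_1(s)\sim\eta_2(s)\sim\eta(s)$. Then
\[
\dd\log\ov=\Big[\Theta+O\Big(\frac{|g_1+\dot\eta_1|+|g_2+\dot\eta_2|}\eta+\frac1{n\eta^2}\Big)\Big]\dd s+\dd N,\qquad\dd[N]\lesssim\frac{\dd s}{n\eta^2},
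\]
where $N$ is a martingale and $|\Theta|\lesssim(g_1+g_2)/\eta$. If $B_1=B_2$, then $\Theta=\av{G_1G_2^*}+\av{G_1G_2}$.
\end{lemma}

\begin{proof}
In this setting the blocks of $\cS$ and $\cT$ acquire coefficients of modulus at most one, so (R1) and (R2) remain valid. Note that $\hs{J_2^{1/2}G_1}^2=\ov/\eta_1$ and $\hs{G_1G_2}^2=\ov/(\eta_1\eta_2)$. The same holds if any $G_j$ is replaced by $G_j^*$. Hence $|\av{G_1RG_1J_2}|\le\|R\|\ov/\eta_1$, which bounds the contribution of $\mathcal R$.

The martingale part of $\dd J$ is $-(G\,\dd H\,J+J\,\dd H\,G^*)$. Since $\|R\|\le\sqrt{2n}\hs R$,
\[
\hs{J_1J_2G_1}\le\|J_1J_2^{1/2}\|\,\hs{J_2^{1/2}G_1}\le\sqrt{2n}\,\ov/\eta_1 .
\]
By (R1) this bounds $\dd[N]$, and also the It\^o correction of the logarithm.

The covariation $\av{\dd J_1\dd J_2}$ is a sum of terms $\av{R_1\,\dd H_1\,R_1'R_2\,\dd H_2\,R_2'}$ with $(R_j,R_j')\in\{(G_j,J_j),(J_j,G_j^*)\}$. By (R2), their $\cT$-parts are $O(\ov/(n\eta^2))$. Their $\cS$-parts are bounded combinations of $\av{R_1'R_2E_a}\av{R_2'R_1E_b}$. One of these two traces contains $J_1$. It is at most $\ov$, because $J_1$ is block diagonal and the diagonal blocks of $G_2$ are those of $\ii J_2$. The other trace is at most $\hs{G_1}\hs{G_2}$. We define $\Theta\ov$ to be the sum of the $\cS$-parts. For $B_1=B_2$, its value follows from \eqref{ward} and \eqref{ric}.
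\end{proof}

The main estimate of this section concerns
\[
\mathcal C_s(z_1,z_2):=\int_0^s\big(\av{G_1G_2^*}+\av{G_1G_2}\big)\,\dd s' .
\]

\begin{proposition}\label{prop:flow}
There are $t_0,K_0>0$ with the following property. Let $t\le t_0$, $z_1\ne z_2$ and $0\le s_1\le t$, and suppose that $K:=n(T-s_1)\ge K_0$. Here $K$ may depend on $n$. Then on $\Omega$, outside an event of probability $C\exp(-cK^{1/6})$, we have at time $s_1$
\[
|e_j|\le K^{-3/4},\qquad\ov\le\frac C{t|z_1-z_2|^2},\qquad\Big|\mathcal C_{s_1}+\log\Big(u_0+(1-u_0)\frac K{nT}\Big)\Big|\lesssim t^{1/3}+K^{-1/3}.
\]
\end{proposition}

\begin{proof}
We condition on $A\in\Omega$ and use the logarithmic time $r:=\log(T/\tau)$, so that $\dd s=\tau\,\dd r$. Let $r_1$ correspond to $s_1$, and set
\[
\kappa:=\frac1{n\tau},\qquad\ve:=\tau^{1/3}+\kappa^{1/3},\qquad\bar\ve:=t^{1/3}+K^{-1/3},\qquad\bar u:=\frac{u_0e^r}{1-u_0+u_0e^r}.
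\]
On $[0,r_1]$ we have $\ve\lesssim\bar\ve$ and $\int\ve\,\dd r\lesssim\bar\ve$. The function $\bar u$ solves $(\log\bar u)'=1-\bar u$. Since $u_0\le2$, it is at most $2$ and increasing up to a factor $2$. We stop all processes at $r_1$, or when one of
\begin{equation}\label{boot}
|e_j|\le\kappa^{3/4},\qquad|h|\le\kappa^{2/3}\sqrt{\bar u},\qquad|\alpha_{jl}|\le\ve,\qquad|b|\le\ve\sqrt{\bar u},\qquad\tfrac12\le u/\bar u\le2
\end{equation}
first becomes an equality. By Lemma~\ref{lem:init}, all these inequalities are strict at $r=0$.

\emph{Step 1: the equations.} We claim that up to the stopping time
\begin{align}
\dd e_j&=O(\ve\kappa^{3/4}+\kappa)\,\dd r+\dd N,&\dd[N]&\lesssim\kappa^2\,\dd r,\label{s1}\\
\dd h&=O(\ve\kappa^{2/3}+\kappa^{3/4})\sqrt{\bar u}\,\dd r+\dd N,&\dd[N]&\lesssim\kappa^2\bar u\,\dd r,\label{s2}\\
\dd\alpha_{jl}&=\big(-\alpha_{jl}+O(\ve^2)\big)\dd r+\dd N,&\dd[N]&\lesssim\kappa^2\,\dd r,\label{s3}\\
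\dd b&=\big(-ub+O(\ve^2\sqrt{\bar u})\big)\dd r+\dd N,&\dd[N]&\lesssim\kappa^2\bar u\,\dd r,\label{s4}\\
\dd\log u&=\big(1-u+O(\ve^2)\big)\dd r+\dd N,&\dd[N]&\lesssim\kappa\,\dd r,\label{s5}\\
\dd\log\ov&=\dd\mathcal C+O(\ve^2)\,\dd r+\dd N,&\dd[N]&\lesssim\kappa\,\dd r,\label{s6}
\end{align}
with a different martingale $N$ in each line. Equation \eqref{s6} is Lemma~\ref{lem:ov}. For the others we use
\[
\|G_j\|\lesssim\tau^{-1},\qquad\hs{G_j}\lesssim\tau^{-1/2},\qquad\hs D\lesssim(\bar u/\tau)^{1/2}.
\]
Writing each difference of products as a sum of terms with one factor $D$, we obtain
\begin{equation}\label{Rb}
\hs{\mathcal R_j}\lesssim\kappa^{3/4}\tau^{-3/2},\qquad\hs{\mathcal R_1-\mathcal R_2}\lesssim\big(|h|+\kappa^{3/4}\sqrt{\bar u}\big)\tau^{-3/2}\lesssim\ve^2\sqrt{\bar u}\,\tau^{-3/2}.
\end{equation}
The martingale part of $\dd D$ is $-(D\,\dd H\,G_1+G_2\,\dd H\,D)$. Now (R1) gives the quadratic variations in \eqref{s1}--\eqref{s4}. For $h$ and $b$ we use here that $\dd h=\Im\,\dd\av D$ and $b=\tau\av{DEG_2^*}$. For \eqref{s5} we use $\hs{D^*D}\le\sqrt{2n}\hs D^2$, which gives $\dd[u]\lesssim\kappa u^2\,\dd r$.

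We turn to the drifts, taken with respect to $r$. By \eqref{dG}, the drift of $e_j$ is $e_j\alpha_{jj}+O(\kappa)$. The drift of $h$ is
\[
h\alpha_{22}+v_1e_1(\alpha_{11}-\alpha_{22})+O(\kappa\sqrt{\bar u}),\qquad\text{where}\quad|\alpha_{11}-\alpha_{22}|=\tau|\av{D(G_1+G_2)}|\lesssim\sqrt{\bar u}.
\]
This proves \eqref{s1} and \eqref{s2}. By \eqref{ric}, \eqref{Rb} and (R2), the drift of $\alpha_{12}$ is $-\alpha_{12}+\alpha_{12}^2-|b|^2+O(\kappa^{3/4})$. The same holds for $\alpha_{jj}$, without the term $|b|^2$. The drift of $b$ is $(k-1+\alpha_{12})b+O(\ve^2\sqrt{\bar u})$. With \eqref{ward}, this proves \eqref{s3} and \eqref{s4}.

The $\cS$-part of $\av{\dd D\,\dd D^*}$ is $\tau^{-2}\dd s$ times $(1+e_1)^2+(1+e_2)^2-2k^2+2|b|^2$. In its $\cT$-part only the two mixed terms survive, by (R2), and they are $O(n^{-1}\tau^{-2}\hs D^2)\,\dd s$. By \eqref{ward} and \eqref{Rb}, the drift of $u$ is therefore
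\[
u(1-u+e_1+e_2)+\tfrac14(e_1-e_2)^2+|b|^2+O(\ve^2\bar u).
\]
Finally, $v_1(e_1-e_2)=h+(v_2-v_1)e_2$ and $|v_1-v_2|\lesssim|z_1-z_2|\lesssim\sqrt{u_0}$. Hence $|e_1-e_2|\lesssim\ve^2\sqrt{\bar u}$, and \eqref{s5} follows.

\emph{Step 2: the martingales.} In each line $\dd[N]\lesssim\phi^2\dd r$, where $\phi$ is $\kappa$, $\kappa\sqrt{\bar u}$ or $\sqrt\kappa$. Since $\kappa$ is proportional to $e^r$, we get $[N]_r\lesssim\phi(r)^2$. Apply the exponential martingale inequality on each interval $[r_1-i-1,r_1-i]$ and sum over $i\ge0$. Outside an event of probability $C\exp(-cK^{1/6})$, this gives $|N|\le\kappa^{-1/12}\phi$ at all times.

\emph{Step 3: closing the bounds.} Integrating \eqref{s1} and \eqref{s2} gives
\[
|e_j|\lesssim\bar\ve\kappa^{3/4}+\kappa^{11/12},\qquad|h|\lesssim(\bar\ve\kappa^{2/3}+\kappa^{3/4})\sqrt{\bar u}.
\]
For a positive increasing integrating factor $I$, integration by parts gives $|I(r)^{-1}\int_0^rI\,\dd N|\le2\sup_{[0,r]}|N|$. With $I=e^r$, equation \eqref{s3} yields $|\alpha_{jl}|\lesssim\ve^2$.

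From now on let $I:=\exp\int_0^ru$. Since $u\ge\bar u/2$, we have $(\log(I\sqrt{\bar u}))'=u+(1-\bar u)/2\ge1/2$. So \eqref{s4} and \eqref{init} yield
\[
\frac{|b|}{\sqrt{\bar u}}\lesssim e^{-r/2}\sqrt t+\int_0^re^{-(r-r')/2}\ve(r')^2\,\dd r'+\kappa^{11/12}\lesssim\sqrt\tau+\bar\ve\ve .
\]
By \eqref{s5}, $I'=uI=u_0e^{r+O(\bar\ve)}$. Hence $I=(1-u_0+u_0e^r)e^{O(\bar\ve)}$ and $u=\bar ue^{O(\bar\ve)}$.

For small $t_0$ and large $K_0$, these bounds strictly improve \eqref{boot}. So the stopping time equals $r_1$. At that time
\[
\mathcal C_{s_1}=\int_0^{r_1}(k+\alpha_{12})\,\dd r=r_1-\log I+O(\bar\ve)=-\log\big(u_0+(1-u_0)e^{-r_1}\big)+O(\bar\ve).
\]
Initially $\ov\le1/T$. Thus \eqref{s6} gives $\ov\lesssim t^{-1}e^{\mathcal C_{s_1}}\lesssim(tu_0)^{-1}$ at time $s_1$.
\end{proof}

\subsection{The contribution of the large entries}
In this subsection constants may depend on $t$.

\begin{lemma}\label{lem:heavy}
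Let $\Gamma:=\I(\Phi_A(\cdot,\bar\eta(\cdot)))$. Then, uniformly in $z$,
\[
\|\Gamma-\E\Gamma-\mathcal H_n\|_p=o(\Sigma_n),\qquad\|g_A(z,\bar\eta)-\E g_A(z,\bar\eta)\|_p=o(n^{-1/2}).
\]
\end{lemma}

\begin{proof}
Let $R$ be a function of $A$, and let $R^{ij}$ be its value when $a_{ij}$ is set to zero. Suppose that
\begin{equation}\label{inc}
|R-R^{ij}|\le(|a_{ij}|\wedge1)\,\xi_{ij}+(|a_{ij}|^2\wedge1)\,\xi'_{ij},
\end{equation}
where $\xi_{ij},\xi_{ij}'$ are bounded and do not depend on $a_{ij}$. Reveal the entries one at a time. The martingale increments of $R$ are bounded. Their conditional variances are at most twice the conditional expectations of $\xi_{ij}^2/n+C\K_n(\xi'_{ij})^2/n^2$. The Burkholder--Rosenthal inequality and the dual Doob inequality give, for $p\ge2$,
\begin{equation}\label{BR}
\|R-\E R\|_p^2\lesssim1+\Big\|\frac1n\sum_{i,j}\xi_{ij}^2\Big\|_{p/2}+\K_n\max_{i,j}\|\xi_{ij}'\|_p^2 .
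\end{equation}

Let $G=G(A-z,\bar\eta(z))$, and define $G^{ij},J^{ij}$ by setting $a_{ij}=0$. Consider the functions $\gamma_{ij}:=G^{ij}_{j'i}$ and $\pi_{ij}:=J^{ij}_{ii}J^{ij}_{j'j'}$ of $z$. We write $\|\cdot\|_*$ for the $C^{m+2}$ norm in $z$. With $a=a_{ij}$, the determinant formula for a rank two perturbation gives
\[
\Phi_A-\Phi_A^{ij}-\log(1+|a|^2v_*^2)=\log(1+w),\qquad w:=\frac{2\Re(a\gamma_{ij})+|a|^2(|\gamma_{ij}|^2+\pi_{ij}-v_*^2)}{1+|a|^2v_*^2}.
\]
We claim that the derivatives of order $m+2$ of the left side are $O(\|w\|_*)$. This is clear if $\|w\|_*\le1/2$. Otherwise it suffices to note that they are always bounded. Indeed, the derivatives of $\Phi_A-\Phi_A^{ij}$ are traces of matrices of bounded norm and bounded rank.

By \eqref{Ib}, the function $R=\ell^{-2-m}(\Gamma-\sum\psi_n(|a_{ij}|^2))$ therefore satisfies \eqref{inc} with
\[
\xi_{ij}=C\|\gamma_{ij}\|_*,\qquad\xi_{ij}'=C\|\pi_{ij}-v_*^2\|_* .
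\]
The matrix $G-G^{ij}$ and its derivatives have norm $O(|a_{ij}|\wedge1)$. Sobolev embedding and the norm bounds on the derivatives of $G$ give $\sum_{i,j}\|G_{j'i}\|_*^2\lesssim n$. So $\sum\xi_{ij}^2\lesssim n+\sum(|a_{ij}|^2\wedge1)$, which is $O(n)$ in every $L^p$. By Lemma~\ref{lem:init}, $\pi_{ij}(z)\to v_*(z)^2$ in probability, uniformly in $i,j$ by exchangeability. All derivatives of $\pi_{ij}$ are bounded, so $\max\|\xi'_{ij}\|_p\to0$. Now \eqref{BR} gives
\[
\|\Gamma-\E\Gamma-\mathcal H_n\|_p^2\lesssim\ell^{4+2m}\big(1+o(\K_n)\big)=o(\Sigma_n^2).
\]

For $R=ng_A(z,\bar\eta)$, Taylor expansion in $a_{ij}$ and the rank bound give \eqref{inc} with $\xi_{ij}=C|((G^{ij})^2)_{j'i}|$ and $\xi'_{ij}=C$. As before, $\|R-\E R\|_p^2\lesssim1+\K_n=o(n)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sup}}
Take $K=1/t$ and $T=t+K/n$. All terms in the proposition have moments that are polynomially bounded in $n$, so we may work on $\Omega$. Let $\mathcal M(z):=\one_\Omega\int_0^t\Tr(G_s(z)\,\dd H)$. These martingales are real. Using $G(Y,\eta)^{\mathsf t}=G(\overline Y,\eta)$ in the real case, we find
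\begin{equation}\label{cov}
[\mathcal M(z),\mathcal M(w)]=\one_\Omega\big(\mathcal C_t(z,w)+\one_{\beta=1}\mathcal C_t(z,\bar w)\big).
\end{equation}
The It\^o term of $\Phi$ is $ng^2\dd s-\frac12\one_{\beta=1}\dd\mathcal C_s(z,\bar z)$. The motion of $\eta$ contributes $-2ngv\,\dd s$. Hence, with $e=g/v-1$,
\begin{equation}\label{ito}
\Phi_{X_t}\Big(z,\frac{vK}n\Big)=\big[\Phi_A(z,Tv)-nTv^2\big]+Kv^2+\int_0^tnv^2e^2\,\dd s-\frac{\one_{\beta=1}}2\mathcal C_t(z,\bar z)+\mathcal M(z).
\end{equation}
We apply $\I$ and treat the terms in turn.

On the support of $f_n$ we have $v=v_*(z_0)+o(1)$. So $\I(Kv^2)=o(1)$. By \eqref{ap1}, we may also replace $v$ by $v_*(z_0)$ on the left, at a cost $o(1)$ in $L^p$.

The function $\eta\mapsto\Phi_A(z,\eta)-n\eta^2/T$ is critical at $Tv$ and has second derivative $O_t(n)$ nearby. By \eqref{strict}, $|Tv-\bar\eta|\le C_t|g_A(z,\bar\eta)-\E g_A(z,\bar\eta)|$. By Lemma~\ref{lem:heavy}, the square bracket therefore equals $\Phi_A(z,\bar\eta)-n\bar\eta^2/T+o(1)$ in $L^p$. By the same lemma it contributes
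\[
\I(\Psi)+\mathcal H_n+o(\Sigma_n),\qquad\Psi(z):=\E\Phi_A(z,\bar\eta(z))-n\bar\eta(z)^2/T .
\]

Proposition~\ref{prop:flow} and \eqref{ap1} give $\|e\one_\Omega\|_{2p}\lesssim(n\tau)^{-3/4}$. So the integral in \eqref{ito} is $O(K^{-1/2})$ in $L^p$.

To bound $\mathcal C_t$ in $L^p$, apply Proposition~\ref{prop:flow} at the times $\max(T-2^iK/n,0)$, $i\ge0$. Let $i_*$ be the least $i$ for which its bound on $\mathcal C$ holds. Then $\PP(\Omega,\,i_*>i)\le C\exp(-c(2^iK)^{1/6})$. On the remaining $i_*$ dyadic intervals use $|\dd\mathcal C/\dd r|\lesssim g_1+g_2$, together with \eqref{ap1} and H\"older's inequality. It follows that the bound on $\mathcal C_t$ holds in $L^p$ on $\Omega$. With \eqref{init} we get
\begin{equation}\label{Clp}
\Big\|\one_\Omega\Big(\mathcal C_t(z,w)+\log\frac{|z-w|^2}{\mathcal N(z,w)}\Big)\Big\|_p\le Ct^{1/3}+\log\Big(1+\frac{C_t}{n|z-w|^2}\Big).
\end{equation}
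Since $n\ell^2\to\infty$ and $\Delta f\in L^q$, H\"older's inequality shows that the last term integrates to $o(1)$ against $|\Delta f_n(z)|\,\dd^2z$. This is true uniformly in $w$, and also for $w=\bar z$. The term $\log\mathcal N$ contributes $o(1)$, because it is uniformly continuous and $\I(1)=0$. So the deterministic terms of \eqref{ito} add up, within $O(t^{1/3})$, to
\[
c_n:=\I(\Psi)+\one_{\beta=1}\I(\log|\Im z|).
\]
Moreover, \eqref{cov}, \eqref{Clp} and $\Delta\log|z|^2=4\pi\delta_0$ show that the bracket $\mathcal V$ of the martingale $\I(\mathcal M)$ satisfies $\|\mathcal V-V_n\|_p\le Ct^{1/3}+o(1)$. By the Dambis--Dubins--Schwarz theorem, $\I(\mathcal M)=\mathcal B(\mathcal V)$ for a Brownian motion $\mathcal B$ independent of $A$. Put $\mathcal Z_n:=\mathcal B(V_n)$. The Burkholder--Davis--Gundy inequality gives $\|\I(\mathcal M)-\mathcal Z_n\|_p\le Ct^{1/6}+o(1)$. This proves the first claim.

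Now assume $\E|\chi|^4<\infty$, and let constants depend on $t$. Put $G=G(A-z,\bar\eta)$, $\bar g=\E g$ and $\lambda=n^{-1}\E\Tr G_{[12]}$. The cumulant expansion to third order gives
\[
\E a_{ij}G_{j'i'}=-\frac{1-t}n\E G_{j'j'}G_{ii'}+O\Big(\frac{\E\xi_{ij}^2}n+\frac{\E\xi_{ij}}{n^{3/2}}+\frac1{n^2}\Big),\qquad\xi_{ij}:=|G_{j'i}|+|G_{j'i'}| .
\]
We have $\sum\xi_{ij}^2\lesssim n$, and normalised traces have variance $O(1/n)$. Taking the trace in $(A-z)G_{[22]}=\ii\bar\eta G_{[12]}$, we obtain $((1-t)\bar g+\bar\eta)\lambda=-z\bar g+O(1/n)$. As $\bar\eta=T\bar g$, this means $\lambda=-z+O(1/n)$. By the choice of $\bar\eta$,
\[
\partial_{\bar z}\Psi=-n\lambda=nz+O(1).
\]
Thus $\I(\Psi)=\I(n|z|^2)+O(\ell)=\frac n\pi\int f_n+O(\ell)$, which proves the second claim.\qed

\subsection{Proof of Proposition~\ref{prop:crit}}
We need the following fact about the hard edge, proved in Appendix~\ref{app:hard}. For $v>0$ let $\rho_v(x):=4x\int_0^va\,\mathsf J_0(2ax)^2\,\dd a$, where $\mathsf J_0$ is the Bessel function. The function $\rho_v$ is bounded.

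\begin{lemma}\label{lem:hard}
Let $Y=Y_n$ be deterministic and invertible, and let $L=L_n\to\infty$. Assume that $g(Y,aL/n)\to v>0$ for every rational $a>0$, and that $\sup_n\sup_{a\ge1}g(Y,aL/n)<\infty$. Let $W$ have independent standard complex Gaussian entries. Then the mean density of the singular values of $nY+\sqrt LW$ converges to $\rho_v$, locally uniformly on $[0,\infty)$.
\end{lemma}

By \eqref{ap1} and interpolation, it suffices to prove the proposition for $p=2$. Passing to subsequences, we may assume that $v_*(z_0)$ has a limit $v$ and that $\Im z_0/\ell$ converges in $[-\infty,\infty]$. All resolvents are now taken at $\eta=y/n$. Put $\gamma:=\int_0^\infty\frac y{x^2+y^2}\rho_v(x)\,\dd x$.

Let $z_j=z_0+\ell\zeta_j$. For almost every fixed $(\zeta_1,\zeta_2)$, each of the numbers $|z_1-z_2|$, $|z_1-\bar z_2|$, $|z_j-\bar z_j|$ is much larger than $n^{-1/2}$. Since $\I(\gamma)=0$, by dominated convergence it is enough to show for such points that
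\begin{equation}\label{dec}
\E\big(g_{X_t}(z_1,\eta)-\gamma\big)\big(g_{X_t}(z_2,\eta)-\gamma\big)\to0 .
\end{equation}

Fix $L\geq1$ and put $s_1=t-L/n$. Write $X_t=X_{s_1}+\sqrt LW/n$, and let $W_1,W_2$ be independent matrices of standard complex Gaussians. For $\theta\in[0,1]$ set
\[
Y_j^\theta:=X_{s_1}-z_j+\frac{\sqrt L}n\big(\sqrt{1-\theta}\,W+\sqrt\theta\,W_j\big),\qquad\Xi(\theta):=\E\prod_{j=1,2}\big(g(Y_j^\theta,\eta)-\gamma\big).
\]
The left side of \eqref{dec} is $\Xi(0)$.

\emph{Step 1: overlaps.} Consider the pair $(Y_1^\theta,Y_2^\theta)$. If $\beta=1$, consider also the pairs $(Y_1^\theta,\overline{Y_2^\theta})$ and $(Y_j^\theta,\overline{Y_j^\theta})$. We claim that $\ov/n\to0$ in probability for each pair.

First omit the last Gaussian term of $Y_j^\theta$. Apply Proposition~\ref{prop:flow} with $T=s_1+K/n$ and $K$ fixed. By \eqref{mono}, $\ov/n=o(1)$ outside an event of probability $C\exp(-cK^{1/6})+o(1)$. Since $K$ is arbitrary, the claim holds in this case. Now add the Gaussian term as a Brownian motion over the time $L/n$, keeping $\eta$ fixed. By Lemma~\ref{lem:ov} and \eqref{ap1}, this changes $\log\ov$ by $O_{L,y}(1)$ in $L^1$. The claim follows. As $\ov/n\le g/y$, the convergence holds in every $L^p$.

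\emph{Step 2: decoupling the noise.} Write $g_j=g(Y_j^\theta,\eta)$, and let $\partial_{ab},\bar\partial_{ab}$ be the complex derivatives in the $(a,b)$ entry. By Gaussian integration by parts, $\Xi'(\theta)$ is $L/n^2$ times a bounded combination of the expectations of $\sum_{a,b}\partial_{ab}g_1\bar\partial_{ab}g_2$ and, if $\beta=1$, of
\[
\sum_{a,b}\partial_{ab}g_1\partial_{ab}g_2,\qquad(g_2-\gamma)\sum_{a,b}\partial_{ab}^2g_1,\qquad(g_1-\gamma)\sum_{a,b}\partial_{ab}^2g_2,
\]
and of their conjugates. We have
\[
\partial_{ab}g=\frac\ii{2n}(G^2)_{b'a},\qquad\bar\partial_{ab}g=\frac\ii{2n}(G^2)_{ab'},\qquad\partial_{ab}^2g=-\frac\ii n(G^2)_{b'a}G_{b'a}.
\]
So each sum is a multiple of $n^{-l}\Tr[G^2E_1\tilde G^lE_2]$, where $l\in\{1,2\}$ and $G,\tilde G$ are the resolvents of one of the pairs in Step 1. This is at most
\[
2(n\eta)^{1-l}\hs G\hs{GE_1\tilde G}\le C_y\,n^2\sqrt{g\,\ov/n}.
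\]
By Step 1 and dominated convergence, $\Xi(0)-\Xi(1)\to0$ for each fixed $L$. Hence the same holds for some sequence $L\to\infty$ with $L/n\to0$, which we now fix.

\emph{Step 3: relaxation.} For $a>0$, Proposition~\ref{prop:flow} with $K=aL/v$, combined with \eqref{mono}, gives $g_{X_{s_1}}(z_j,aL/n)\to v$ in probability. By \eqref{ap1} and a dyadic union bound, $\sup_{a\ge1}g_{X_{s_1}}(z_j,aL/n)\le C$ with probability $1-O(1/L)$. So Lemma~\ref{lem:hard} applies conditionally on $X_{s_1}$, along almost surely convergent subsequences.

We have $g(Y_j^1,\eta)=\sum_iy/(x_i^2+y^2)$, where the $x_i$ are the singular values of $nY_j^1$. The terms with $x_i>x$ sum to at most $(2y/x)\,g(Y_j^1,x/n)$, which is small in $L^p$ for large $x$. Therefore $\E[g(Y_j^1,\eta)\mid X_{s_1}]\to\gamma$ in probability, and in $L^2$ by \eqref{ap1}. Since $Y_1^1$ and $Y_2^1$ are independent given $X_{s_1}$, we get $\Xi(1)\to0$. This proves \eqref{dec}.\qed

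\section{GFT: Proof of Proposition~\ref{prop:gft}}\label{sec:gft}

\begin{proof}[Proof of Lemma~\ref{lem:nu}]
By Assumption~\ref{ass}, the covariance matrix of $\mu$ on $\R^\beta$ is positive definite. The same is true for the law $\mu_0\le2\mu$ obtained by conditioning $\mu$ on a large ball.

Any mean, positive definite covariance and third cumulant tensor can be realised by a finitely supported law. Indeed, write the tensor as a finite sum $\sum_ix_i^{\otimes3}$. Take $\sum_i\xi_ix_i$, where the $\xi_i$ are independent centred two-point variables with third moment one and very small variance. Then add an independent symmetric vector with finitely many values to complete the covariance, and a constant to fix the mean.

So for small $c>0$ there is a finitely supported law $\mu_1$ with the same first and third moments as $\mu_0$, whose second moment matrix is smaller by $(c/\beta)\,\mathrm{Id}$. Take $\nu=(\mu_1-\mu_0)/c$.
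\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gft}]
Let $\tilde\mu$ be the entry law of $\sqrt nX_t$. Let $\sqrt nX^\theta$ have i.i.d.\ entries with law $(1-\theta)\tilde\mu+\theta\mu$, and put $P_\theta:=1+\E F(X^\theta)^p$. Let $F^\zeta$ be the value of $F(X^\theta)$ with the $(i,j)$ entry replaced by $\zeta\in\R^\beta$, and let $\phi_{ij}(\zeta):=\E(F^\zeta)^k$. Then
\begin{equation}\label{interp}
\frac\dd{\dd\theta}\E F(X^\theta)^k=\sum_{i,j}\int\phi_{ij}(x/\sqrt n)\,(\mu-\tilde\mu)(\dd x).
\end{equation}

By \eqref{ap2} and \eqref{Ib}, the derivatives of $F^\zeta$ have all moments bounded by $C_\delta$. Moreover $\|F^\zeta\|_p\le\|F(X^\theta)\|_p+C_\delta\log(2+|\zeta|)$. Here we used that the original entry $x_{ij}$ is independent of the others and that $\log(2+|x_{ij}|)$ has bounded moments. Write $\phi=\phi_{ij}$. H\"older's inequality gives
\[
|\nabla^l\phi(\zeta)|\le C_\delta P_\theta(1+|\zeta|),\qquad1\le l\le4 .
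\]
Put $\omega:=\frac1{2\beta}\Delta\phi$. Then
\[
|\omega(\zeta)-\omega(0)-\zeta\cdot\nabla\omega(0)|\le C_\delta P_\theta|\zeta|^2 ,
\]
by Taylor's theorem for $|\zeta|\le1$ and term by term for $|\zeta|>1$. Since $(X_s)_{ij}$ is centred with variance at most $1/n$, we get $\E\omega((X_s)_{ij})=\omega(0)+O_\delta(P_\theta/n)$. By Lemma~\ref{lem:nu} and a fourth order Taylor expansion,
\[
\int\phi(x/\sqrt n)\,\nu(\dd x)=-\frac{\omega(0)}n+O_\delta\Big(\frac{P_\theta}{n^2}\Big).
\]
The heat equation now gives
\[
\int\phi(x/\sqrt n)\,(\tilde\mu-\mu)(\dd x)=t\int\phi(x/\sqrt n)\,\nu(\dd x)+\frac1n\int_0^t\E\omega((X_s)_{ij})\,\dd s=O_\delta\Big(\frac{tP_\theta}{n^2}\Big).
\]
So \eqref{interp} is $O_\delta(tP_\theta)$. For $k=p$, Gronwall's inequality gives $P_\theta\le C_\delta P_0$. Integrating \eqref{interp} over $\theta$ completes the proof.
\end{proof}

\appendix

\section{A priori bounds under two moments}\label{app:ap}

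In this appendix the entries of $\sqrt nX$ have an admissible law with variance $\varsigma$, and $Y=X-z$.

\begin{lemma}\label{lem:quad}
Let $\xi$ be a vector with i.i.d.\ admissible entries. Let $Q\ge0$ be deterministic, and put $d:=\Tr Q/\|Q\|$.
\begin{enumerate}
\item[(i)] $\E|\xi^*Q\xi-\varsigma\Tr Q|=o(\Tr Q)$ as $d\to\infty$.
\item[(ii)] For every deterministic vector $x$ we have $\PP\big((\xi+x)^*Q(\xi+x)\le c\Tr Q\big)\le Ce^{-cd}$. This remains true if one coordinate of $\xi$ is set to zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The off-diagonal part has second moment at most $2\Tr Q^2\le2(\Tr Q)^2/d$. Truncating at height $R$ bounds the centred diagonal part in $L^1$ by $\big(R^2d^{-1/2}+2\E|\xi_1|^2\one_{|\xi_1|>R}\big)\Tr Q$.

(ii) Let $\xi'$ be an independent copy of $\xi$, and put $y_j:=\frac12(\xi_j-\xi_j')\one(|\xi_j-\xi_j'|\le R)$. By uniform integrability, we can fix $R$ so that $\E|y_j|^2\ge c$. If the $\epsilon_j$ are independent random signs, then
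\begin{equation}\label{signs}
(\xi_j)_j\overset{\rm d}=(\xi_j-y_j+\epsilon_jy_j)_j .
\end{equation}
By Hoeffding's inequality, $\sum_jQ_{jj}|y_j|^2\ge c\Tr Q$ outside an event of probability $Ce^{-cd}$, even if one $j$ is omitted. Condition on $\xi,\xi'$, and insert the right side of \eqref{signs} into $\|Q^{1/2}(\,\cdot+x)\|$. This gives a convex, $R\|Q\|^{1/2}$-Lipschitz function of the signs, with mean square at least $\sum_jQ_{jj}|y_j|^2$. Talagrand's concentration inequality proves the claim.
\end{proof}

\begin{lemma}\label{lem:low}
There is $\vartheta>0$ such that $\PP(g_X(z,\eta)<\vartheta)\le C\exp(-c(n\eta)^{1/3})$ for $0<\eta\le1$.
\end{lemma}

\begin{proof}
We will show that for small $\vartheta$ and all $\eta\le2$,
\begin{equation}\label{gap}
\PP(\vartheta\le g\le2\vartheta)\le Ce^{-cN},\qquad N:=\lfloor(n\eta)^{1/3}\rfloor .
\end{equation}
This implies the lemma. Indeed, the rows $Y_i$ are independent with $\E\|Y_i\|^2\le2$, and $J_{ii}\ge\eta/(\eta^2+\|Y_i\|^2)$. So for $\eta\in[1,2]$ we have $g\ge\vartheta$ with probability $1-e^{-cn}$. Also $g(2\eta)\le2g(\eta)$. Hence if $g(\eta)<\vartheta$, then $g(2^i\eta)\in[\vartheta,2\vartheta]$ for some $i$, and we sum \eqref{gap} over $i$.

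To prove \eqref{gap} we may assume that $n\eta$ is large. Let $S=\{1,\dots,N\}$. Let $G^S$ be the resolvent for $Y$ with the rows and columns in $S$ removed, and let $g^S:=(2n)^{-1}\Im\Tr G^S$. By interlacing, $|g-g^S|\lesssim N/(n\eta)$. We condition on this minor and assume that $g^S\in[\vartheta/2,3\vartheta]$. By the Schur formula, the submatrix of $G$ indexed by $S\cup S'$ is $\Pi^{-1}$, where
\begin{equation}\label{schur}
\Pi=H|_{S\cup S'}-\ii\eta-\big(x_a^*G^Sx_b\big)_{a,b\in S\cup S'} .
\end{equation}
Here $x_a$ is the column $a$ of $H$ without the coordinates in $S\cup S'$. These $2N$ vectors are independent. The conditional mean of $\Pi$ is $\Pi_0=-Z-\ii\omega$, with $\omega:=\eta+\varsigma g^S$. Thus $\Im\Pi_0^{-1}$ is the scalar
\begin{equation}\label{gain}
\frac\omega{\omega^2+|z|^2}\ge\Big(1+\frac\varrho2\Big)g^S .
\end{equation}
If $\omega^2\le\varrho(1-\varrho)/2$, this inequality follows from $\omega^2+|z|^2\le\varsigma(1-\varrho/2)$. Otherwise the left side is bounded below in terms of $\varrho$, and the inequality holds for small $\vartheta$.

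Fix a small $\epsilon>0$. For $i=1,\dots,N$ in turn, reveal the vectors $x_i,x_{i'}$ and the entries $(i,j),(j,i)$ of $X$ with $j\le i$. Call $i$ \emph{good} if both of the following hold.
\begin{itemize}
\item The diagonal entries of $\Pi-\Pi_0$ at $i$ and $i'$ have modulus at most $\epsilon$.
\item Consider the off-diagonal entries of $\Pi-\Pi_0$ that connect $i,i'$ to each other, or to $j,j'$ for a good $j<i$. The sum of their squared moduli is at most $\epsilon^2/N$.
\end{itemize}
If $j$ is good and $a\in\{j,j'\}$, then $\|G^Sx_a\|^2=\|(G^S)^*x_a\|^2=x_a^*(\Im G^S)x_a/\eta\le C/\eta$. Also $\Tr|G^S|^2\le Cn/\eta$. So each entry in the second condition has conditional second moment $O(1/(n\eta))$. By Lemma~\ref{lem:quad}(i) and Markov's inequality, the conditional probability that $i$ is not good is $o(1)+O(N^2/(\epsilon^2n\eta))$, which tends to zero as $n\eta\to\infty$. By Azuma's inequality, all but $\epsilon N$ indices are good, with probability $1-e^{-cN}$.

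On this event let $\hat\Pi$ be the principal submatrix of $\Pi$ on the good indices $i,i'$. It is within $2\epsilon$ in norm of the corresponding submatrix of $\Pi_0$. The matrix $\Pi^{-1}-\hat\Pi^{-1}\oplus0$ has rank at most $2\epsilon N$. Since $\Im\Pi^{-1}\ge0$, interlacing and \eqref{gain} give
\begin{equation}\label{toolarge}
\frac1{2N}\sum_{a\in S\cup S'}J_{aa}\ge(1-3\epsilon)\Big(\Big(1+\frac\varrho2\Big)g^S-\frac{C\epsilon}{\vartheta^2}\Big)\ge\Big(1+\frac\varrho4\Big)g ,
\end{equation}
if $\epsilon$ is small enough.

We have shown that the event that $g\in[\vartheta,2\vartheta]$ and \eqref{toolarge} fails has probability at most $e^{-cN}$. By exchangeability, the same is true for a uniformly random set $S$ of size $N$. Given $X$, the left side of \eqref{toolarge} is then nonnegative with mean $g$. By Markov's inequality, \eqref{toolarge} fails with conditional probability at least $\varrho/5$. This proves \eqref{gap}.
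\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ap}]
Let $\check Y$ be $Y$ without its row $Y_i$. Let $\hat Y$ be $\check Y$ without its $j$-th column, which we call $x$. Put
\[
\check J:=\eta(\check Y^*\check Y+\eta^2)^{-1},\qquad\hat J:=\eta(\hat Y\hat Y^*+\eta^2)^{-1}.
\]
The Schur formula gives
\begin{equation}\label{diag}
\frac1{J_{ii}}=\eta+Y_i\check JY_i^*,\qquad\frac1{\check J_{jj}}=\eta+x^*\hat Jx .
\end{equation}
Both $\check J$ and $\hat J$ have norm at most $1/\eta$ and trace at least $ng-C/\eta$. By Lemma~\ref{lem:low} and Lemma~\ref{lem:quad}(ii), we have $J_{ii}+\check J_{jj}\le C$ outside an event of probability $C\exp(-c(n\eta)^{1/3})$. For $\eta>1$ this is trivial. The bound also holds, uniformly in $\zeta$, when $x_{ij}$ is replaced by $\zeta$. Applying it at $\lambda\eta$ and using \eqref{mono}, we get
\[
\PP(J_{ii}+\check J_{jj}>C\lambda)\le C\exp\big(-c(\lambda n\eta)^{1/3}\big),\qquad\lambda\ge1 .
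\]
So $J_{ii}$ and $\check J_{jj}$ have all moments bounded by $C_\delta$. Since $g=n^{-1}\sum_{i\le n}J_{ii}$, and hence $\E(g-C)_+\le\E(J_{11}-C)_+$, both parts of \eqref{ap1} follow.

Up to a term independent of $\zeta$, we have $\Phi^\zeta=-\log J_{ii}$. By \eqref{diag}, $1/J_{ii}=\check J_{jj}|\zeta-\zeta_0|^2+b_0$, where $\zeta_0\in\C$ and $b_0>0$ do not depend on $\zeta$. With $\lambda(\zeta):=(J_{ii}\check J_{jj})^{1/2}$, this gives
\[
|\nabla^l_\zeta\Phi^\zeta|\lesssim\lambda(\zeta)^l,\qquad|\Phi^\zeta-\Phi^0|\le2\log\big(1+|\zeta|(\lambda(\zeta)+\lambda(0))\big).
\]
The moment bounds above now imply \eqref{ap2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sub}]
Take $i=1$ above, and let $w$ be a unit vector in the kernel of $\check Y$. Then $\check J\ge ww^*/\eta$. At $\eta=1/n$ this gives $|w_j|^2\le\check J_{jj}/n$, so that $\E\max_j|w_j|^4\lesssim1/n$.

Represent the first row as in \eqref{signs}. By Chebyshev's inequality, $\sum_j|y_jw_j|^2\ge c$ outside an event of conditional probability $C\max_j|w_j|^2$. Apply the Berry--Esseen theorem to the real or the imaginary part of $\sum_j\epsilon_jy_jw_j$. This gives
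\[
\PP(\sqrt n|Y_1w|\le x)\lesssim x+n^{-1/4}.
\]
For $\eta=\epsilon/n$ with $\epsilon\le1$, \eqref{diag} and \eqref{mono} give
\[
n\eta J_{11}(\eta)\le\min\Big(\frac{\epsilon^2}{n|Y_1w|^2},\,J_{11}(1/n)\Big).
\]
Choosing $x=\sqrt\epsilon$, we get $\E[n\eta g]\lesssim\epsilon^{1/4}+n^{-1/8}$. Since $n\eta g(\eta)\le g(1/n)$, interpolation with \eqref{ap1} gives $\|n\eta g\|_p\lesssim\epsilon^c+n^{-c}$. Integrating $\partial_\eta\Phi=2ng$, we find for any fixed $B>0$ that
\begin{equation}\label{mid}
\|\Phi_X(z,\delta/n)-\Phi_X(z,n^{-B-1})\|_p\le C\delta^c+C_Bn^{-c}\log n .
\end{equation}

For the remaining range we use \cite[Theorem 2.1]{TV1}. It applies to a matrix of i.i.d.\ copies of a complex variable with finite nonzero variance, shifted by a deterministic matrix of polynomially bounded norm. In our setting it states that for each $D>0$ there is $B$ such that $\PP(\|(X-z)^{-1}\|\ge n^B)\le C_Dn^{-D}$, uniformly in $|z|\le1$.

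Put $R(z):=\Phi_X(z,n^{-B-1})-\Phi_X(z,0)\ge0$. Outside this exceptional event we have $R(z)\le1/n$. In any case,
\[
R(z)\le2n\log(\|X\|+2)+2\sum_i\log_+\frac1{|z-\sigma_i|},
\]
so that $\int_{\operatorname{supp}f}\E R(z_0+\ell\zeta)^{2p}\,\dd^2\zeta\lesssim(n\log n)^{2p}$. For $p\ge q/(q-1)$, the H\"older and Cauchy--Schwarz inequalities give
\[
\E|\I(R)|^p\lesssim n^{-p}+C_Dn^{-D/2}(n\log n)^p .
\]
Take $D=4p$ and combine this with \eqref{mid}.
\end{proof}

\section{The hard edge with a source: Proof of Lemma~\ref{lem:hard}}\label{app:hard}

We use the following formula of Desrosiers and Forrester, in the form given in \cite[Proposition 1.1]{FL} with $r=\nu_0=0$. If $Y_0$ has squared singular values $d_i>0$, then the squared singular values of $Y_0+W$ have mean density
\begin{equation}\label{kernel}
\frac1{2\pi\ii}\int_0^\infty\dd u\oint\dd w\;\mathsf J_0(2\sqrt{u\lambda})\,\mathsf J_0(2\sqrt{w\lambda})\,\frac{e^{w-u}}{u-w}\prod_i\frac{u+d_i}{w+d_i}
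\end{equation}
at $\lambda$. The contour encircles the points $-d_i$ counterclockwise, but not $u$.

We take $Y_0=nY/\sqrt L$ and $\lambda=x^2/L$. Let $s_i$ be the singular values of $nY/L$, so that $d_i=Ls_i^2$. For $\Re\omega>0$ put
\[
\hat g(\omega):=\frac1L\sum_i\frac\omega{\omega^2+s_i^2},\qquad\phi(\omega):=\frac1L\sum_i\log(\omega^2+s_i^2)-\omega^2 .
\]
Then $\phi'=2\hat g-2\omega$, and $\hat g(a)=g(Y,aL/n)$ for $a>0$. Since $\Re\hat g>0$, Vitali's theorem gives $\hat g\to v$, and so $\phi''\to-2$, locally uniformly. The function $\hat g(a)/a$ is decreasing, so $\phi$ has a unique positive critical point $a_*$, and $a_*\to v$. We claim that
\begin{equation}\label{saddle}
\phi(a)-\phi(a_*)\le-c(a-a_*)^2\quad(a>0),\qquad\Re\phi(a_*+\ii y)-\phi(a_*)\ge cy^2\quad(y\in\R).
\end{equation}

The first bound holds on $[a_*/2,2a_*]$ because $\phi''\to-2$. It extends to the left because $\phi$ is increasing there, and to the right because $\phi'(a)\le-2a/3$ there. The second bound holds for bounded $y$, again because $\phi''\to-2$. For large $|y|$ and $\omega=a_*+\ii y$, its left side equals
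\[
y^2+\frac1L\sum_i\log\frac{|\omega^2+s_i^2|}{a_*^2+s_i^2}.
\]
Since $\hat g(|y|)\le C$, there are $O(L|y|)$ terms with $s_i\le2|\omega|$. Each of them is at least $-C\log|y|$, because $|\omega^2+s_i^2|\ge a_*^2$. The other terms are at least $-Cy^2/s_i^2$, so they sum to at least $-CL|y|$. This proves \eqref{saddle}.

In \eqref{kernel} substitute $u=La^2$, and deform the $w$ contour to the parabola $w=L\omega^2$, $\omega=a_*+\ii y$. The factor $e^w$ justifies the deformation at infinity. The pole $w=u$ is crossed exactly when $a<a_*$. After multiplication by $\dd\lambda/\dd x=2x/L$, the residues contribute
\[
4x\int_0^{a_*}a\,\mathsf J_0(2ax)^2\,\dd a\longrightarrow\rho_v(x).
\]
For the remaining double integral use \eqref{saddle}, together with $|\mathsf J_0(2\omega x)|\le e^{2x|y|}$ and $|\omega|\le|a+\omega|$. It is at most
\[
Cx\int_0^\infty\!\!\int_\R\frac{a\,e^{2x|y|}}{|a-a_*|+|y|}\,e^{-cL((a-a_*)^2+y^2)}\,\dd y\,\dd a=O(L^{-1/2}),
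\]
locally uniformly in $x$.\qed

\end{document}
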